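\documentclass[pra,aps,onecolumn]{revtex4}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\G}{{\cal G}}
\newcommand{\T}{{\cal T}}
\newcommand{\Rr}{{\cal R}}
\newcommand{\D}{{\cal D}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Def}{{\rm Def}}
\def\vfi{\varphi}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title{\large\bf Stable classical ground states without long-range order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
In every dimension $d\geq3$ there is an open set of radial pair interactions for which the ground state of identical classical particles breaks no symmetry. The interactions consist of a hard core, a fixed continuous part of finite range, and an arbitrary short-range perturbation that is small in a Lipschitz norm. For an interval of chemical potentials all ground state configurations have the same local statistics, and so have large clusters of minimal energy. This statistics is a point process which is invariant under every Euclidean motion and is mixing. The ground state therefore has no positional or orientational long-range order, and no Bragg peak other than the central one. Crystallization, even in the wide sense that includes quasicrystals, is not a generic property of pair interactions.
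\end{abstract}
\maketitle

The crystallization conjecture asserts that cold matter breaks the translation invariance of its Hamiltonian, and that it does so for a wide class of interactions \cite{Rad87,BL}. S\"ut\H o \cite{Su} found three-dimensional pair interactions with crystalline ground states. Crystallization has also been proved for Lennard-Jones-like and Coulomb interactions in the plane \cite{The,MS}, with a three-body term in space \cite{FT}, and for completely monotone interactions in dimensions 8 and 24 \cite{CKMRV}. Behind these examples lies the question whether order is the rule. Could a structure without long-range order, a turbulent crystal \cite{Ru} or an ideal glass \cite{KL}, be the true ground state, and remain so when the interaction is slightly changed?

Exceptions to periodicity have long been known, but they were not shown to be stable. They include a one-dimensional example \cite{HR} and the aperiodic ground states of Ref.~\cite{Su}, which have the same energy as crystals. The pinwheel and quaquaversal tilings \cite{Rad94,CR} are isotropic and have no Bragg peaks \cite{MPS}, but they are not known to minimize any radial pair interaction. Disordered ground states have been found numerically for tuned interactions with up to four bodies \cite{ZST}. On a lattice, Mi\c{e}kisz \cite{Mie97} obtained a nonperiodic ground state that is stable against nearest-neighbor perturbations; stability against all finite-range perturbations is listed as open in Ref.~\cite{Mie26}. For generic summable lattice interactions the ground state is weakly mixing but not mixing, so it retains some long-range order \cite{EM}.

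We show that the complete absence of long-range order can be stable. The particles are identical, they move in continuous space, and they interact through a radial pair potential. The potential is designed for the purpose and has finitely many corners, like the soft disk potential of Ref.~\cite{Rad81}. We make no claim about any particular physical interaction, about $d=2$, or about open sets of smooth potentials.

{\em Definitions and notations.---}
An interaction is a function $\vfi$ of the distance, equal to $+\infty$ below some $r_c>0$. A configuration is a subset of $\R^d$ with mutual distances at least $r_c$. We write $|Y|$ for the number of points of a finite configuration and $|\Lambda|$ for the volume of a domain. Let
\[
U(Y)=\sum_{\{y,y'\}\subset Y}\vfi(|y-y'|),\qquad
U(Y|X)=U(Y)+\sum_{y\in Y}\sum_{x\in X}\vfi(|y-x|).
\]
As in Ref.~\cite{Su}, $X$ is a {\em ground state configuration for chemical potential $\mu$} ($\mu$GSC) if, for every bounded $\Lambda$, the set $Y=X\cap\Lambda$ minimizes $U(Y|X\setminus\Lambda)-\mu|Y|$ over all $Y\subset\Lambda$. Perturbations are locally Lipschitz functions on $[r_c,\infty)$, with the norm
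\[
\|\psi\|=\mathop{\rm ess\,sup}_{r\geq r_c}\,(1+r)^{2d+2}\big(|\psi(r)|+|\psi'(r)|\big).
\]
A {\em state} is a probability measure on configurations. States converge weakly with respect to local convergence of configurations. The {\em local statistics} $[X]_\Lambda$ of $X$ in $\Lambda$ is the law of $X-y$, with $y$ uniform in $\Lambda$. A translation invariant state is {\em mixing} if the covariance of any two square integrable observables tends to zero when one of them is translated to infinity.

The proof rests on a Peierls inequality: the energy exceeds its optimal value by at least a constant times the number of defects. Such an inequality survives all small perturbations only if defects cannot change the number of occurrences of a local pattern by more than a multiple of their own number. This is the strict boundary condition of Ref.~\cite{Mie97}. We establish it, in the presence of holes and strain, for a hierarchical polycrystal in which every grain contains smaller grains turned through an irrational angle.

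\medskip
{\em THEOREM. Let $d\geq3$. There are an interaction $\vfi_0$ of finite range, continuous and piecewise linear outside its hard core, a state $\PP$ of density $\rho_0>0$, and $\varepsilon>0$ with the following properties. For every $\vfi=\vfi_0+\psi$ with $\|\psi\|<\varepsilon$ there is a number $e<0$ for which (ii) and (iii) hold.\\
(i) $\PP$ is invariant under all translations, rotations and reflections, and it is mixing.\\
(ii) Let $e<\mu<e+\varepsilon$. Every configuration in the support of $\PP$ is a $\mu$GSC. Conversely, if $X$ is any $\mu$GSC and $\Lambda$ is a cube of side $\ell\to\infty$, then, uniformly in the position of $\Lambda$,
\[
[X]_\Lambda\to\PP,\qquad |X\cap\Lambda|=\rho_0\ell^d+O(\ell^{d-1}).
\]
Moreover, $\PP$ is the only translation invariant state that minimizes the mean of $U(X\cap\Lambda)-\mu|X\cap\Lambda|$ per unit volume as $\ell\to\infty$.\\
(iii) The infimum of the energy of $n$ particles in $\R^d$ is $en+O(n^{1-1/d})$. If $|X_n|=n$ and $U(X_n)=en+o(n)$, then $[X_n]_{\Lambda_n}\to\PP$, where $\Lambda_n$ is the set of points within distance $\sqrt d$ of $X_n$.}
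\medskip

By (ii), every $\mu$GSC has the autocorrelation of $\PP$. By (i), its diffraction is isotropic and has no atom except at the origin. In particular, no $\mu$GSC is a crystal or a quasicrystal. The density fluctuations are nevertheless of surface order, as in a crystal. The state $\PP$ is the same for all $\psi$, and $\psi$ may be a small multiple of any smooth rapidly decaying function.

We first construct the polycrystal, then local rules that enforce it (Lemmas 1--3). Lemma 4 is the strict boundary condition. Lemmas 5 and 6 turn the rules into a pair interaction. The letter $C$ denotes constants that may depend on the construction, but not on the configuration.

{\em Marked tilings.---}
Let $\Theta$ be the rotation of the $(x_1,x_2)$ plane through the angle with cosine $4/5$ and sine $3/5$. The points of $5\Theta\Z^d$ belong to both grids $\Z^d$ and $\Theta\Z^d$. Consider a box $B=\Theta\prod_i[0,5a_i]$ with integers $a_i\geq a_0$. We tile $B$ by unit cubes of the rotated grid, and its complement by what is left of the unit cubes of the straight grid. The interior of a straight cube meets at most one facet of $B$. The tiles are therefore convex polytopes, and they have finitely many shapes. Each tile remembers the cube it came from.

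A {\em contact} is a $(d-1)$-dimensional intersection of two tiles. A {\em marking} gives each tile a {\em frame}, that is, an isometry of $[0,1]^d$ onto its cube, and gives each contact an {\em arrow} pointing from one of its tiles to the other. A {\em model} is an isometric image of the cubic tiling, or of the tiling of some box $B$ and its complement, with an arbitrary marking. In the {\em standard} model the tiles are the cubes of $\Z^d$, the frames are translations, and the arrows point in the positive coordinate directions.

The {\em type} of a tile in a model is the collection of marked tiles and contacts within distance $r_0$ of it, expressed in its frame; cf.\ the collared tiles of Ref.~\cite{AP}. The constant $r_0$ depends only on $d$ and is fixed in the proof of Lemma 4; $a_0$ is fixed in Lemma 2. The set $\G$ of types is finite, and the relative frames in a type are rational. The type of the standard tiles is $\gamma_0$.

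A {\em typed tile} is a frame together with a type. It {\em predicts} a marked neighborhood of itself. Two typed tiles {\em fit} if each is the neighbor predicted by the other across a contact, and both predict the same marked tiles and contacts within distance $r_0$ of that contact.

\medskip
{\em LEMMA 1. Let $t$ belong to a set of typed tiles. Suppose that each member within distance $r_0$ of $t$ has a fitting member across each of its contacts. Then all the marked tiles and contacts predicted by $t$ occur in the set.}
\medskip

{\em Proof of Lemma 1.---}
Join $t$ to a predicted object by a segment of length at most $r_0$. In the predicted patch choose a chain of tiles from $t$ to the object, such that the successive contacts meet the segment in order. By induction, each tile of the chain occurs and makes the same predictions as $t$ along the rest of the segment, because the rest lies within $r_0$ of the contact just crossed. $\Box$

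A {\em gadget} is a model that coincides with the standard one outside a bounded region. Its {\em excess} is the vector in $\Z^\G$ that counts its types in a large cube, minus the same vector for the standard model. Let $W_0\subset\R^\G$ be the span of all excesses, and let $W=\R\gamma_0\oplus W_0$. Functions on $\G$ are extended linearly to $\R^\G$. The volume of a tile defines such a function, $\vol$, which vanishes on $W_0$.

\medskip
{\em LEMMA 2. If $a_0$ is large, there is a radius $r_1$ with the following property. If $\lambda:\G\to\R$ vanishes on $W$, then in every model
\be\label{flux}
\lambda(t)=\sum_{t'}J(t,t').
\ee
Here $J$ is antisymmetric, vanishes beyond distance $r_1$, is determined by the congruence class of the marked patch of radius $r_1$ around either tile, and satisfies $|J|\leq C\max|\lambda|$.}
\medskip

{\em Proof of Lemma 2.---}
Call the right side of (\ref{flux}) a divergence. Fix the unmarked tiling and regard the marks as independent uniform random variables. Take the orthogonal (Hoeffding) decomposition
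\[
\lambda(t)=\bar\lambda(t)+\sum_A\lambda_A(t).
\]
Here $A$ runs over the nonempty sets of marks within $r_0$ of $t$, and $\lambda_A(t)$ depends only on the marks in $A$ and has mean zero in each of them. The total of $\lambda$ vanishes in every gadget, so it does not depend on the marks in any bounded region. Hence $\sum_t\lambda_A(t)=0$ for every $A$. Let $t$ send $\lambda_A(t)$, in equal shares, to the tiles that carry the marks of $A$. Each tile receives zero in total, so $\lambda-\bar\lambda$ is a divergence.

On the cubic tiling $\bar\lambda$ is constant. Summing $\lambda-\bar\lambda$ over a large cube of the standard model shows that this constant is zero. Thus $\bar\lambda$ is supported near $\partial B$. The flux through a large cube is the same in a gadget as in the standard model, where it vanishes. Hence $\sum_t\bar\lambda(t)=0$ for every $B$.

Suppose now that what is left of $\lambda$ is a local function of the unmarked tiling, has total zero for every $B$, and is supported near the faces of $B$ of dimension at most $k$. Along a $k$-face, away from its boundary, this function is periodic. Parallel $k$-faces are carried into one another by isometries that preserve both grids: translations in $5\Theta\Z^d$, reflections of $x_3,\ldots,x_d$, and quarter turns of the $(x_1,x_2)$ plane. The function therefore has the same mean on all of them. Letting the $k$ sides of $B$ parallel to these faces tend to infinity, we see that the mean is zero.

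A periodic function of mean zero is the divergence of a periodic flux of bounded range. We average this flux over the symmetries of the tiling near an infinitely extended face, and use it wherever the surroundings are, up to a large distance, those of such a face. What is then left is supported near the faces of dimension at most $k-1$. After the step $k=0$ nothing is left. The radii involved depend only on $r_0$ and $d$, and we take $a_0$ larger than all of them. The bound on $J$ follows by linearity. $\Box$

{\em The substitution.---}
To {\em subdivide} a tile, dilate it by an integer $N$ and cut it along the unit grid of its frame. The pieces, its {\em children}, receive translates of that frame. Contacts inside the parent receive the standard arrows of that frame, and contacts on its boundary inherit the arrow of the parent's contact. Subdivision maps models to models and gadgets to gadgets, and the type of a tile determines the types of its children. It thus defines matrices $S_N$ on $\R^\G$ which preserve $W_0$ and satisfy $S_NS_{N'}=S_{NN'}$.

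The children of a given type are described by linear inequalities and congruences in $N$ and their grid position. The number of integer solutions of such a system is a quasi-polynomial in $N$ for large $N$ \cite{Wo}. Hence, for all large multiples $N$ of a fixed integer,
\[
S_N=\sum_{k=0}^dN^kE_k
\]
with rational matrices $E_k$. Each $E_k$ preserves $W_0$. Comparing constant terms in $S_NS_{N'}=S_{NN'}$ gives $E_0^2=E_0$. All but $O(N^{d-1})$ children are standard, so $E_d\gamma=\vol(\gamma)\gamma_0$, and $E_d$ vanishes on $W_0$.

The terms with $1\leq k\leq d-1$ describe walls and edges inherited from higher levels. We cancel them by inserting gadgets. Choose finitely many gadgets whose excesses $\xi_i$ span $W_0$. Let $H$ consist of $\Theta$ and the linear symmetries of the cube. For each $h\in H$ we include a gadget containing a tile of type $\gamma_0$ whose frame has linear part $h$. Choose rational functions $\alpha_{ki}$ on $\G$ such that $E_k\xi=\sum_i\alpha_{ki}(\xi)\xi_i$ for $\xi\in W_0$, and put
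\[
n_i(\gamma)=C_*N^{d-1}\vol(\gamma)-\sum_{k=1}^{d-1}N^k\alpha_{ki}(\gamma).
\]
For a large integer $C_*$ and sufficiently divisible $N$, these are positive integers of order $N^{d-1}$.

In the subdivided tile of type $\gamma$ we insert $n_i(\gamma)$ translates of the $i$th gadget, for each $i$. We place them on a cubic array of large constant spacing, around an interior point of the tile. This {\em stock} has diameter $O(N^{1-1/d})$. The result is the {\em block} of $\gamma$, and $\sigma$ denotes the substitution of blocks for typed tiles. If the types of a tiling are the true ones, the same holds for its image under $\sigma$, and every patch of radius $r_1$ in the image occurs in a model.

The matrix of $\sigma$ is $M\gamma=S_N\gamma+\sum_in_i(\gamma)\xi_i$. It preserves $W$, and $M=E_0$ on $W_0$. Hence there is $\xi_*\in W$ with $\vol(\xi_*)=1$ and $M\xi_*=N^d\xi_*$, and
\be\label{idem}
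F(\xi_*)=0\quad\Longrightarrow\quad F\circ(M^2-M)=0\ \mbox{ on }W.
\ee
The term $E_0$, which describes corners, has not been cancelled. It is dealt with in Lemma 4.

{\em Labels.---}
An {\em address} $c$ is a type together with one child in its block. That child has a type $\gamma(c)$. We shall give it a {\em role} $\omega(c)$, which is a nonempty set of assignments of one bit to each of its contacts. A {\em label} is a pair $(c,v)$ with $v\in\omega(c)$. Its type is $\gamma(c)$, and its {\em status} is $s=(\gamma(c),\omega(c),v)$. A labelled tile is a frame together with a label. Through its address it {\em names} a parent, which is a typed tile $N$ times larger. Two labelled tiles {\em match} across a contact if:

(M1) they fit;

(M2) they name the same parent when the contact is interior to the parent, and otherwise they name parents which fit across the contact containing it;

(M3) their bits on the contact agree.

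\noindent
We make these rules reproduce themselves on the level of blocks, by the fixed-point method of Durand, Romashchenko and Shen \cite{DRS}. The additional properties (b) and (c) below are obtained with a form of dual-rail logic.

\medskip
{\em LEMMA 3. For a suitable, arbitrarily large $N$ the roles can be chosen as follows. For each type $\gamma$, the assignments of bits to the contacts of the children in its block that obey all roles correspond bijectively to the labels $(c,v)$ of type $\gamma$. Denote the resulting labelled block by $\Sigma(c,v)$.\\
(a) Two labelled tiles which fit match if and only if their blocks match along their common boundary.\\
(b) The children split, in a way that depends only on $\gamma$, into those whose bits depend only on $c$ and those whose bits depend only on the status $s$.\\
(c) For fixed $c$, the number of children of any given status does not depend on $v$.\\
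(d) There is $\alpha>0$, independent of $N$, such that a child within distance $\alpha N$ of another block has only zero bits, unless it lies on a wire leading to a contact with that block. In that case it carries the bit of this contact.}
\medskip

{\em Proof of Lemma 3.---}
By the choice of its role, a child can serve as a piece of wire, a Boolean gate, a constant, a free source or a dead end. Unused contacts, including all those of the stock, carry $0$. We build a circuit in each block.

First we express (M2) as an equality of words. Given an address $c$ and a contact $j$ of its tile, let $w_j(c)$ describe the following data in the frame of the tile at the tail of the arrow of $j$. If $j$ is interior to the parent, the data is the parent itself. Otherwise it consists of the marked tiles and contacts that the parent predicts within $r_0$ of its own contact containing $j$. In a canonical encoding the words have a common length $O(\log N)$. Two fitting tiles satisfy (M2) exactly when their words agree.

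For each congruence class of pairs of framed tiles with an arrow on their contact, fix rational points $y,y',y''$ in the relative interior of the contact, with $y''$ close to $y'$. The frames and the arrow leave no symmetry, so the two tiles agree on these points. Among the contacts of their children choose {\em ports}: one near $Ny$ for each bit of a word, one near $Ny'$, and the translate of the latter by $N(y''-y')$. For sufficiently divisible $N$ this translation preserves both grids. The ports of the contact $j$ will carry $w_j(c)$, $v_j$ and $1-v_j$, respectively. This gives (a).

The circuit has two parts. The first is the {\em reader}, which is the space-time diagram of a fixed Turing machine run for $\lfloor\sqrt N\rfloor$ steps. It is a flat array of identical circuits of bounded size. Its input consists of $c$, a table $\omega$ and words $w_j$, supplied by free sources, followed by $\gamma$ and a {\em plan} $\Pi$, supplied by constants. The plan, described below, specifies all blocks and all roles. The machine accepts exactly when $c$ is the canonical code of an address with type $\gamma$, role $\omega$ and words $w_j$. We impose acceptance and lead the bits of $w_j$ to their ports.

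The second part, the {\em checker}, imposes $v\in\omega$. Read $v$ as an integer modulo $q=2^p$, where $p$ is the number of contacts of $\gamma$. Call two wires a {\em twin} if they are translates of one another and carry complementary bits. A {\em unit} is a circuit with input $(\omega,v)$, whose outputs are $(\omega,v+1)$, a copy of $v$, and the truth value of $v\in\omega$. Each bit of $v$ and $v+1$ enters or leaves as a twin, and the unit imposes complementarity on the entering twins. We connect $q$ translates of the unit in series. The first unit receives $\omega$ from the reader and $v$ from free sources. Its truth value is required to be $1$, and its twin carrying $v_j$ is continued to the last two ports of the contact $j$. All other unused outputs go to dead ends. The sources and dead ends of a twin are again translates of one another.

The admissible assignments are now in bijection with the labels of type $\gamma$. The bits in the checker and its twins depend only on $\omega$ and $v$, and all others only on $c$. This is (b). Corresponding children of the $q$ units have the same type and role, and the units see each residue modulo $q$ exactly once. The two wires of a twin consist of children with the same types and roles, and carry one $0$ and one $1$. The dead ends for the truth values receive $|\omega|-1$ ones in total. Everything else is independent of $v$. This is (c).

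It remains to lay out the circuit and to close the self-reference. In the undilated tile, represent the stock, the reader and the gates of the checker by distinct interior points. Represent the wires by polygonal arcs with rational vertices, respecting the prescribed translations, with a single arc for all the bits of one word. The arcs reach the boundary only at the points $y,y',y''$, and transversally. Because $d\geq3$, arcs in general position are disjoint except at their ends.

Now dilate by $N$. A wire consists of the children met by its arc. The arc of a word is replaced by $O(\log N)$ parallel wires. Near the gates, the ports and the input of the reader, the wires are connected by patterns of size $(\log N)^{O(1)}$, with the same pattern in translated copies. The reader and the stock have diameter $o(N)$ and obstruct nothing. Property (d) follows from the drawing.

The plan lists $N$ and, for every block, the position and the numbers $n_i$ of the stock, the position and the cell of the reader, the segments of the wires, and the children and roles of the connecting patterns. The row of constants that spells $\Pi$ is only located, with the convention that its $i$th member emits the $i$th bit of $\Pi$. Thus $\Pi$ has length $(\log N)^{O(1)}$. Given a plan in this format and a code $c$, one can check that $c$ is an address and compute its type, role and words in polynomial time. We take for the reader a machine that does so. It depends neither on $N$ nor on the content of the plan, and for large $N$ it halts in fewer than $\sqrt N$ steps. $\Box$

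We fix such an $N$, large compared with $r_1$ and with the constants $C_0,C_1,C_2$ below. A tiling of $\R^d$ by labelled tiles is {\em perfect} if all neighbors match. Perfect tilings exist, because $\Sigma^k(t)$ has no mismatch and contains arbitrarily large balls.

{\em Counting in the presence of defects.---}
Put $R=12\sqrt d$. The {\em atlas} is the finite set of triples $(t,t',h)$ such that some perfect tiling contains two tiles at distance at most $R+1$, with labels $t,t'$ and relative frame $h$.

An {\em $\eta$-packing} is a finite set $\T$ of labelled tiles in which any two tiles at distance at most $R/2$ have a relative frame within $\eta$ of one that the atlas allows for their labels. A tile of $\T$ is a {\em defect} if one of its predicted neighbors is missing. Let $Z$ consist of one point from each defect. Tiles on the outer boundary of $\T$ are defects too.

Away from $Z$ a packing can be straightened. Let $V$ be a ball, or a ball with a smaller ball removed, the ratio of the radii being at most $N^5$. Suppose that $V$ meets a tile, and that its distance from $Z$ exceeds both $20\sqrt d$ and a tenth of its smallest radius. The exact relative frames of nearby tiles, read from the atlas, are consistent on triples when $\eta$ is small. Since $d\geq3$, $V$ is simply connected, so they can be integrated to exact frames for all tiles near $V$. Interpolating the motions that bring the tiles into these frames gives a map whose derivative is within $C\eta$ of $O(d)$.

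By John's theorem \cite{Jo}, such a map differs on every ball from an isometry by at most $C\eta$ times the radius. For small $\eta$ it is therefore injective on $V$ and, up to an isometry, moves points by a negligible fraction of the smallest radius. Within $V$ we may thus argue as if $\eta=0$. Each geometric step of the next proof takes place in one such $V$ and tolerates these errors.

\medskip
{\em LEMMA 4. There are $C$ and $\eta_0>0$ with the following property. Let $f(t)$, $|f|\leq1$, depend on the congruence class of the exact labelled patch within distance $r\geq1$ of $t$. Then there is $\bar f$, $|\bar f|\leq C$, such that for every $\eta_0$-packing
\be\label{sbc}
\Big|\sum_tf(t)-\bar f\,\vol(\T)\Big|\leq Cr^d|Z|.
\ee
The sum is over the tiles farther than $Cr$ from $Z$, and $f$ is evaluated on the straightened patch.}
\medskip

{\em Proof of Lemma 4.---}
Put $\ell_k=N^k$. Let $\T_k$ be the set of labelled tiles $T$ of scale $\ell_k$ whose $k$-fold block $\Sigma^k(T)$ occurs in $\T$. Suppose that a member of $\T_k$ and all members within $3\sqrt d\,\ell_{k+1}$ of it have all their matching neighbors. Then (M2) forces the whole block of its parent, and the blocks of the adjacent parents, to be present. By Lemma 3 the parent belongs to $\T_{k+1}$ and has all its matching neighbors. By induction there is $C_0=C_0(d)$ such that every tile farther than $C_0\ell_k$ from $Z$ lies in a member of $\T_k$ that has all its matching neighbors. In particular, every perfect tiling is the image under $\Sigma$ of a perfect tiling.

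{\em Reduction to types.} Choose the least $k\geq2$ with $\alpha\ell_{k-1}\geq r+2\sqrt d$. For $T\in\T_k$ far from $Z$, let $f_k(T)$ be the sum of $f$ over $\Sigma^k(T)$. We claim that $f_k(T)$ depends only on the label of $T$. The type of $T$ determines the types of the tiles of level $k-1$ just outside $T$, and hence the addresses of their children. By Lemma 3(d), those children which lie within $\alpha\ell_{k-1}$ of $T$ have bits that either vanish or are read from ports of the children of $T$. So their labels are determined, and with them all the labels that enter $f_k(T)$.

Set $f_k=0$ on labels that never occur in this way, and let $f_{k+1},f_{k+2},\ldots$ be the successive sums over children. By Lemma 3(b),
\[
f_{k+1}(c,v)=g(c)+g'(s)
\]
for some functions $g$ and $g'$. The addresses of the children of a tile depend only on its type, and by Lemma 3(c) the sum of $g'$ over these children does not depend on $v$. Hence $f_{k+2}$ is a function of the address alone, and $f_{k+3}$ is a function of the type alone. Write
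\[
f_{k+3}=\bar fN^{d(k+3)}\vol+F,\qquad F(\xi_*)=0,
\]
and put $G=F\circ M$ and $n_0=k+4$. Then $|\bar f|\leq C$ and $|G|\leq Cr^d$. At most $Cr^d|Z|$ tiles lie within $C\ell_{n_0}$ of $Z$. It therefore suffices to prove
\be\label{goal}
\Big|\sum_{T\in\T_{n_0}}G(T)\Big|\leq C|Z|\max|G|.
\ee
By (\ref{idem}) and Lemma 2, $G\circ M-G$ is a divergence. Passing from one level to the next thus produces errors only near $Z$. There may, however, be arbitrarily many levels. We show that an isolated cluster of defects produces no error at all.

{\em Few clusters are not isolated.} Call a point {\em $n$-quiet} if the points of $Z$ within $\ell_{n+3}$ of it form a set of diameter at most $\ell_{n-1}$. Among the points that are not $n$-quiet take a maximal family with mutual distances at least $10\ell_{n+3}$, and let $b_n$ be its size. Let $\nu(a)$ be the least number of sets of diameter at most $a$ that cover $Z$. Take an optimal cover for $a=\ell_{n-1}$. Near each point of the family, two of its sets can be merged into one of diameter at most $\ell_{n+4}$. Hence $b_n\leq\nu(\ell_{n-1})-\nu(\ell_{n+4})$, and
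\be\label{bn}
\sum_{n\geq1}b_n\leq5|Z|.
\ee

{\em Isolated clusters can be repaired.} The tiles are convex and have finitely many shapes. Hence there is $C_1=C_1(d)$ such that, in any block and for any point $x$, the children farther than $C_1$ from $x$ are connected by chains of contacts that stay farther than $C_0+1+2\sqrt d$ from $x$. Let $\Rr_k$ be the set of typed parents named by the members of $\T_{k-1}$ farther than $(C_1+1)\ell_{k-1}$ from $Z$.

We claim that within $\ell_{n+3}/4$ of an $n$-quiet point the following holds. For $k=n,n+1,n+2$, the set $\Rr_k$ is either empty or a tiling whose types are the true ones, and
\be\label{repair}
\Rr_n=\sigma\Rr_{n+1},\qquad \Rr_{n+1}=\sigma\Rr_{n+2}.
\ee
Indeed, the nearby defects lie within $\ell_{n-1}$ of some point $x$. Take a member of $\Rr_k$. By connectedness and (M2), all its children farther than $C_1\ell_{k-1}$ from $x$ are present and name it as their parent. Each of its contacts contains contacts of such children far from $x$, so by (M2) it has a fitting neighbor in $\Rr_k$ across each contact. By Lemma 1, all the tiles it predicts belong to $\Rr_k$. Their children fill the space outside a small ball around $x$ and leave no room for children of other members. This proves the first assertion.

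Outside a ball of radius $C_2\ell_k$ around $x$, with $C_2=C_2(d)$, both $\Rr_k$ and $\sigma\Rr_{k+1}$ consist of the typed tiles of $\T_k$. We fix $r_0>2C_2+3\sqrt d$. Then every marked tile and contact in the ball is predicted by a tile outside it. The two marked tilings therefore agree in the ball too, and so do their types. This proves (\ref{repair}).

{\em Summation over the levels.} Let $\Phi_n$ be the sum of $G$ over the members of $\Rr_n$ located at $n$-quiet points. Let $Q$ be the set of members of $\Rr_{n+1}$ around which all points within $2r_1\ell_{n+1}$ are both $n$-quiet and $(n+1)$-quiet. The points that are not $n$-quiet are covered by $b_n$ balls of radius $10\ell_{n+3}$. Hence, up to errors of at most $C(b_n+b_{n+1})\max|G|$,
\[
\Phi_{n+1}\approx\sum_QG,\qquad \Phi_n\approx\sum_QG\circ M,\qquad \sum_Q(G\circ M-G)\approx0.
\]
The second relation follows from the first identity in (\ref{repair}). By the second identity, the patches of radius $r_1$ around the members of $Q$ occur in models. Lemma 2 then gives the third relation, since the flux cancels between members of $Q$.

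The sum in (\ref{goal}) differs from $\Phi_{n_0}$ by at most $C(|Z|+b_{n_0})\max|G|$. Also $\Phi_n=0$ for large $n$, because $\T$ is finite. Summing over $n$ and using (\ref{bn}) proves (\ref{goal}). $\Box$

{\em The interaction.---}
Choose $a>0$ such that each shape of tile contains a ball of radius $a$. Put $m=2(d+2)^2$. To each label $t$ attach a {\em molecule} $P_t=\{x_{t,1},\ldots,x_{t,m}\}$, lying within $a/10$ of the center of that ball. We take all the coordinates of all the points $x_{t,i}$ algebraically independent. Replacing each tile of a perfect tiling by its molecule gives a {\em perfect configuration}.

Let $\D_0$ be the set of distances within molecules. Let $\D_1$ be the set of distances $|x_{t,i}-hx_{t',j}|$ with $(t,t',h)$ in the atlas. The former are at most $a/5$ and the latter at least $9a/5$. The first part of the next lemma is of the kind used to reconstruct generic point sets from unlabelled distances \cite{BK}.

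\medskip
{\em LEMMA 5. (a) A set of at least $2d+1$ points whose distances all belong to $\D_0$ is congruent to a subset of a molecule.\\
(b) If $g$ is an isometry and all distances between $P_t$ and $gP_{t'}$ belong to $\D_1$, then $(t,t',g)$ is in the atlas.}
\medskip

{\em Proof of Lemma 5.---}
(a) Map each pair of the given set to the unique edge of a molecule that has the same length. The Cayley--Menger determinant of any $d+2$ of the points vanishes. If the distinct squared lengths among these points were algebraically independent, it would also vanish when all are set equal to $1$. This is impossible, since $\R^d$ contains no regular simplex with $d+2$ vertices. So the image edges are dependent.

The distances from a generic point to at most $d$ others are independent over the coordinates of the remaining points. A minimal dependent set of edges therefore has all degrees at least $d+1$. It has at least $\binom{d+2}{2}$ edges, with equality only for a complete graph on $d+2$ vertices. Hence the pairs of any $d+2$ points are mapped bijectively onto the edges of such a graph. In particular the map is injective.

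Every triple of points is the intersection of two sets of $d+2$ points, so triangles are mapped to triangles. The edges at a given point, of which there are at least four, are thus mapped to pairwise adjacent edges, and these have a common vertex. This defines a map of points that induces the map of edges. It is the required congruence.

(b) The isometry $g$ is determined rationally by $d+1$ points of $P_t$, $d+1$ points of $P_{t'}$, and the $(d+1)^2$ squared distances between the former and the images of the latter. Its entries therefore lie in the field generated by the coordinates of at most $2(d+1)(d+2)$ of the points $x_{\cdot,\cdot}$. Choose distinct points $x\in P_t$ and $y\in P_{t'}$ that are not among these. By hypothesis $|x-gy|^2=|z-hw|^2$ for some molecule points $z,w$ and a rational $h$ from the atlas. This is a polynomial identity in the remaining coordinates. It forces either $(z,w)=(x,y)$ and $g=h$, or $(z,w)=(y,x)$ and $g=h^{-1}$. The atlas is symmetric, so (b) follows. $\Box$

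Let $\D_c\subset\D_1$ consist of the distances $|x_{t,1}-hx_{t',2}|$ for pairs of tiles in contact. By the same comparison of polynomials, an atlas pair has exactly two pairs of points at a distance in $\D_c$ if its tiles are in contact, and none otherwise. We give the distances of $\D=\D_0\cup\D_1$ the following weights. If the label $t$ has $p(t)$ contacts, each distance within $P_t$ has weight $1-\kappa p(t)/\binom m2$. The distances of $\D_c$ have weight $\kappa$, and all others have weight $0$. Denote the weight of $b\in\D$ by $w_b$. Let $r_c=\frac12\min\D_0$ and, for $r\geq r_c$,
\be\label{phi0}
\vfi_0(r)=A\,\delta(r)-\sum_{b\in\D}w_b\Big(1-\frac{|r-b|}{\eta}\Big)_+,\qquad
\delta(r)=\min\Big\{1,\ \frac{{\rm dist}(r,\D)}{\eta},\ (R+1-r)_+\Big\}.
\ee
We choose $\kappa$ small, then $A$ large, and then $\eta$ small.

Let $X$ be a finite configuration, and let $\Delta$ be the sum of $\delta(|x-y|)$ over its pairs. Discard all particles that belong to a pair with $\delta=1$; there are at most $2\Delta$ of them. All remaining distances up to $R$ are within $\eta$ of $\D$. The remaining particles therefore split into clusters, inside which the distances are near $\D_0$.

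By Lemma 5(a) and compactness, for small $\eta$ no cluster has more than $m$ points, and each cluster of $m$ points is close to a congruent copy of a molecule. We call such a cluster a molecule of $X$ and surround it by the corresponding tile. By Lemma 5(b) and compactness, these tiles form an $\eta_0$-packing $\T$. A complete graph on an affinely spanning set is infinitesimally rigid. Hence the relative frame of two nearby tiles deviates from the atlas by at most $C\eta\sum\delta$, where the sum is over the pairs of their $2m$ particles.

Call a particle {\em stray} if it is not in a molecule, and put
\[
\Def(X)=\Delta+\#\{\mbox{stray particles}\}+|Z|.
\]

\medskip
{\em LEMMA 6. There is $\rho_0>0$ such that $\big||X|-\rho_0\vol(\T)\big|\leq C\,\Def(X)$ for all finite $X$. If $\|\psi\|$ is small, there is $e<0$ such that the energy of $\vfi_0+\psi$ satisfies
\be\label{Peierls}
\frac\kappa2\,\Def(X)\leq U(X)-e|X|\leq C\,\Def(X).
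\ee}

{\em Proof of Lemma 6.---}
The first assertion is Lemma 4 for a constant $f$. The constant $\rho_0$ is the density of any perfect configuration, so it is positive.

Let $U_0$ be the energy of $\vfi_0$, and put $e_0=-(m-1)/2$. Because of the hard core, each particle has a bounded number of others within range, independently of $\kappa$, $A$ and $\eta$. The wells in (\ref{phi0}) that involve discarded particles contribute at least $-C\Delta$. In a cluster of fewer than $m$ points they contribute at least $-(m-2)/2-C\kappa\geq e_0+1/4$ per particle. A molecule with label $t$ gains at most $\binom m2-\kappa p(t)$ from its own pairs. Sharing equally with its neighbors, it gains at most $\kappa$ from each contact that is present. Its energy is thus at least $e_0m$, plus $\kappa$ for every missing neighbor. For large $A$ it follows that
\be\label{U0}
\kappa\,\Def(X)\leq U_0(X)-e_0|X|\leq C\,\Def(X).
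\ee
The upper bound holds because the depth reached in a well differs from its full weight by at most $\delta$.

Now write $\psi=\sum_{n\geq0}\psi_n$, where $\psi_n$ is supported in $r\leq2^{n+1}$ and $|\psi_n|+|\psi_n'|\leq C2^{-(2d+2)n}\|\psi\|$. Pairs that involve a stray particle contribute at most $C\|\psi\|\Def(X)$ in all. For a tile $t$ farther than $C2^n$ from $Z$, let $f_n(t)$ be half the $\psi_n$-energy between each of its particles and all others, computed in the straightened patch. Then $|f_n|\leq C2^{-(d+2)n}\|\psi\|$. By Lemma 4, the sum of $f_n$ equals $\bar f_n\vol(\T)$ up to an error $C2^{-2n}\|\psi\||Z|$. The same bound holds for the actual $\psi_n$-energy of the tiles within $C2^n$ of $Z$.

It remains to compare actual and straightened distances. For a pair in the range of $\psi_n$, they differ by at most $C2^n$ times the sum of $\delta$ within distance $C2^n$ of the pair. Each term of $\Delta$ is used by at most $C2^{2dn}$ pairs. The resulting error is at most $C2^{-n}\|\psi\|\Delta$.

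Summing over $n$ and using the first assertion, we find that the $\psi$-energy of $X$ is $e_\psi|X|+O(\|\psi\|\Def(X))$, where $e_\psi=\rho_0^{-1}\sum_n\bar f_n=O(\|\psi\|)$. Together with (\ref{U0}) this gives (\ref{Peierls}) with $e=e_0+e_\psi$. $\Box$

{\em Proof of the theorem.--- (i)}
Let $\Omega$ be the compact space of perfect tilings. We first show that it carries only one translation invariant probability measure. Take a continuous function on $\Omega$ that depends on a bounded neighborhood of the origin. Its average over a tile of level $n$, with label $t$ and orientation $u\in O(d)$, is $a_n(t,u)+O(N^{-n})$ for some continuous $a_n$. At level $n+k$ the average is $L^ka_n+O(N^{-n})$, where
\[
(La)(t,u)=\sum_{\rm children}\frac{\vol(t')}{N^d\vol(t)}\,a(t',uu').
\]
Here $t'$ is the label of a child and $u'$ its orientation relative to the parent.

Fix an unused child in the block of $\gamma_0$ that has the orientation of its parent, and let $t_*$ be its label. By the choice of the stock, every $\Sigma^2(t)$ contains tiles with label $t_*$ in each of the relative orientations $h\in H$. So $L^2$ contracts the oscillation of functions of $t$ alone.

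The set $H$ contains the identity and generates a dense subgroup of $O(d)$. Indeed, $\Theta$ has infinite order, and its conjugates by the symmetries of the cube rotate all the coordinate planes. For every nontrivial irreducible representation $\pi$ of $O(d)$, the average of $\pi(h)$ over $H$ therefore has norm less than $1$. For functions $a(t,u)=\langle\zeta,\pi(u)\beta(t)\rangle$ it follows that $L^2$ strictly contracts $\max_t\|\beta(t)\|$. By the Peter--Weyl theorem, $L^ka$ converges uniformly to a constant for every continuous $a$.

Averages over tiles of high level, and hence over large cubes, thus converge uniformly to a constant. This is the asserted uniqueness. Since $O(d)$ preserves $\Omega$, it preserves the invariant measure. Let $\PP$ be the image of this measure on perfect configurations. It is the only translation invariant state supported by them.

Isotropy and ergodicity imply mixing, as was observed for the pinwheel tiling in Ref.~\cite{mix}. We recall the argument. Take a finite-dimensional $O(d)$-invariant subspace of $L^2(\PP)$ orthogonal to the constants. The sum of the spectral measures of an orthonormal basis is rotation invariant, and by ergodicity it has no atom at the origin. It is a mixture of uniform measures on spheres, so its Fourier transform tends to zero at infinity. The same is then true of every measure absolutely continuous with respect to it. Correlations therefore decay on each such subspace. These subspaces span a dense set in the orthogonal complement of the constants, and (i) follows.

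{\em (ii)} Let $\Lambda$ be a cube of side $\ell$ and $Y\subset\Lambda$ a configuration. Let $V(Y)$ be the volume of the part of $\Lambda$ that its tiles do not cover. The overlaps of the tiles have total volume at most $C\Delta$, so
\[
\big|\vol(\T)-\ell^d+V(Y)\big|\leq C\ell^{d-1}+C\,\Def(Y).
\]
If $0<\mu-e<\varepsilon$ and $\varepsilon$ is small, Lemma 6 gives
\be\label{gc}
U(Y)-\mu|Y|\geq-(\mu-e)\rho_0\ell^d+\frac\kappa4\Def(Y)+(\mu-e)\rho_0V(Y)-C\ell^{d-1}.
\ee
Let $Y_0$ consist of the molecules of those tiles of a perfect tiling which lie in $\Lambda$, at distance at least $1$ from its boundary. Then $\Def(Y_0)$ and $V(Y_0)$ are $O(\ell^{d-1})$, and
\be\label{trial}
U(Y_0)-\mu|Y_0|=-(\mu-e)\rho_0\ell^d+O(\ell^{d-1}).
\ee
Let $X$ be a $\mu$GSC. The interaction of $X\cap\Lambda$ with $X\setminus\Lambda$ is $O(\ell^{d-1})$, and so is that of $Y_0$. Comparing (\ref{gc}) with (\ref{trial}), we obtain
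\[
\Def(X\cap\Lambda)+V(X\cap\Lambda)=O(\ell^{d-1}),
\]
uniformly in the position of $\Lambda$. This gives the estimate of $|X\cap\Lambda|$.

Fix a radius $r$. For all $y\in\Lambda$ outside a set of volume $o(\ell^d)$, the ball of radius $r$ around $y$ meets a tile, contains no defect and no stray particle, and contributes $o(1)$ to $\Delta$. Every limit of $[X]_\Lambda$ is therefore supported by perfect configurations. It is also translation invariant, so it equals $\PP$.

By (\ref{gc}) and (\ref{trial}), the least mean energy density of a translation invariant state is $-(\mu-e)\rho_0$, and $\PP$ attains it. In any state attaining it, the expectation of $\Def+V$ is $o(\ell^d)$. The preceding argument shows that this state is $\PP$.

Finally, suppose that some $X$ in the support of $\PP$ could lower $U-\mu|\cdot|$ by an amount $g>0$ through a change in a bounded region. Take a large ball around that region. Congruent copies of the patch of $X$ in this ball occur with positive frequency in every perfect configuration. Make the same change in a positive density of disjoint copies inside $Y_0$. If the ball is large enough, the decay of $\psi$ ensures that each change gains at least $g/2$. For large $\ell$ this contradicts (\ref{gc}) and (\ref{trial}). Hence $X$ is a $\mu$GSC.

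{\em (iii)} The lower bound $en$ is contained in (\ref{Peierls}). For the upper bound take $Y_0$ with $0\leq n-|Y_0|=O(n^{1-1/d})$, and place the remaining particles far away from it and from each other. If $U(X_n)=en+o(n)$, then $\Def(X_n)=o(n)$ by (\ref{Peierls}). The set $\Lambda_n$ then has volume $n/\rho_0+o(n)$, and all but $o(n)$ of this volume lies in tiles far from the defects and the stray particles. As in (ii), every limit of $[X_n]_{\Lambda_n}$ is translation invariant and supported by perfect configurations, so it equals $\PP$. This concludes the proof of the theorem. $\Box$

In summary, identical particles in three or more dimensions can have a unique ground state that is isotropic and mixing, and this behavior persists on an open set of radial pair interactions and chemical potentials. Any general proof of crystallization must therefore use more than the range, the symmetry and the genericity of the interaction in the Lipschitz sense. The corners of $\vfi_0$ are used to prevent elastic relaxation under the perturbation. Whether an open set of smooth interactions behaves in the same way, and what becomes of this state at a fixed positive temperature, is not decided here.

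\end{document}
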